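# Multilinear complex Gaussian kernels have only Gaussian maximizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb proved that Gaussians determine the $L^p\to L^q$ norm ($p\le q$) of a linear operator with a complex Gaussian kernel, and the norm of a multilinear form with a positive Gaussian kernel. We prove the corresponding theorem for multilinear forms with arbitrary complex Gaussian kernels, when all exponents are at most 2. The bound 2 cannot be raised. Each argument may carry a Lebesgue, mixed Lebesgue, modulation or Schatten norm. We deduce a necessary and sufficient condition for Brascamp–Lieb inequalities with a quadratic phase, and we compute exact norms of the Weyl product and of twisted convolution.

## 1. Introduction

Cordero, Toft and Wahlberg [CTW] determined the exponents for which the bilinear Weyl product is bounded on modulation spaces. Several of their necessary conditions come from testing on Gaussians. Is this test decisive, and does it give the exact norm? The Weyl product is a multilinear map with an oscillating Gaussian kernel, and we study the question for all such maps.

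### Setting

The pairing $\langle u,\varphi\rangle=\int u\varphi$ is bilinear. A *Gaussian* is a function $ce^{-\pi x\cdot Ax}$ with $c\ne0$, $A$ complex symmetric and $\operatorname{Re}A>0$. A *Gaussian kernel* is a distribution $K$ on $\mathbb R^n$ of the form
$$\langle F,K\rangle=c\int_W e^{-\pi x\cdot Qx}F(x)\,dx,$$
where $c\neq0$, $W$ is a linear subspace, and $Q$ is complex symmetric with $\operatorname{Re}Q\ge0$ on $W$. It is *nondegenerate* if it is a Gaussian. For $\mathbb R^n=\mathbb R^{n_1}\times\dots\times\mathbb R^{n_m}$ put
$$\Lambda_K(f_1,\dots,f_m)=\langle f_1\otimes\dots\otimes f_m,K\rangle .$$

We call the following spaces *admissible*.

* **(a)** $L^{p,q}(\mathbb R^k\times\mathbb R^l)$ with $1\le q\le p\le2$. The inner norm is $L^p$ in the first variable. This includes $L^p$ for $1\le p\le 2$.
* **(b)** The modulation space $M^{p,q}(\mathbb R^k)$ with $1\le q\le p\le2$. Its norm is $\|Vf\|_{L^{p,q}}$, where $Vf(x,\xi)=\int f(y)e^{-|y-x|^2-iy\cdot\xi}\,dy$.
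* **(c)** The Schatten class $S^p$ with $1\le p\le2$, viewed as a space of integral kernels on $\mathbb R^k\times\mathbb R^l$.

### Previous results

* Beckner [Be] found the sharp Hausdorff–Young constant. Beckner and Brascamp–Lieb [BL] found the sharp Young constant.
* Lieb [L1] proved that Gaussians suffice for complex kernels when $m=2$, for maps $L^p\to L^q$ with $1<p\le q<\infty$ and in some further cases. For general $m$ he proved it for positive kernels. Bennett, Carbery, Christ and Tao [BCCT] characterized finiteness in the positive case.
* For multilinear oscillatory forms there are decay estimates under nondegeneracy hypotheses [CLTT]. For twisted convolution the exact norm is known under Young's scaling relation (Klein–Russo [KR], see also [O]), and when two of the three exponents equal 2 (Lieb [L2]).
* Qiu and Xiong [QX1] recently proved the sharp Hausdorff–Young inequality for the Weyl transform. Gao and Adesso [GA] proved Gaussian optimality for Gaussian maps from $L^2$ into $S^r$, $r>2$. In our language these are bilinear forms on $L^p\times S^p$ and $L^2\times S^{r'}$. Qiu and Xiong [QX2] also proved the sharp Young inequality for the beam splitter, which is a positive map.

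I know of no general theorem for forms that are both multilinear and oscillatory.

### Results

**Theorem 1.** *Let $K$ be a Gaussian kernel and let $X_1,\dots,X_m$ be admissible spaces on $\mathbb R^{n_1},\dots,\mathbb R^{n_m}$.*

*(i) The following equality holds in $(0,\infty]$:*
$$\sup_{f_j\in\mathscr S\setminus0}\frac{|\Lambda_K(f_1,\dots,f_m)|}{\prod_j\|f_j\|_{X_j}}=\sup_{g_j\ \mathrm{Gaussian}}\frac{|\Lambda_K(g_1,\dots,g_m)|}{\prod_j\|g_j\|_{X_j}}.$$

*(ii) If $K$ is nondegenerate and all exponents exceed 1, then $\Lambda_K$ attains its norm on $\prod X_j$. The maximizer is unique up to scalar factors and consists of Gaussians.*

By duality, the theorem covers multilinear maps into $L^r$ or $S^r$ with $r\ge2$, and into $L^{r,s}$ or $M^{r,s}$ with $2\le r\le s$.

Next let $\ell_j:\mathbb R^k\to\mathbb R^{n_j}$ be linear maps with $\bigcap\ker\ell_j=0$. Let $R\ge0$ and $S$ be real symmetric matrices. In the symplectic space $P_j=\mathbb R^{n_j}\times\mathbb R^{n_j}$ put $N_j=0\times\mathbb R^{n_j}$, and define
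$$\mathcal Z=\Big\{(\ell_jx,\xi_j)_{j=1}^m:\ Rx=0,\ \ Sx+\sum_j\ell_j^{T}\xi_j=0\Big\}\subset\bigoplus_j P_j .$$

**Theorem 2.** *Let $1\le p_j\le2$. The inequality*
$$\Big|\int_{\mathbb R^k}e^{-\pi x\cdot Rx+\pi i x\cdot Sx}\prod_jf_j(\ell_jx)\,dx\Big|\le C\prod_j\|f_j\|_{p_j}\qquad(f_j\in\mathscr S)$$
*holds with some $C<\infty$ if and only if, for all isotropic subspaces $I_j\subset P_j$,*
$$\dim\Big(\mathcal Z\cap\bigoplus_j I_j\Big)\le\sum_j\Big(\frac{\dim I_j-\dim(I_j\cap N_j)}{p_j}+\frac{\dim(I_j\cap N_j)}{p_j'}\Big).\tag{1}$$

For the products on $\mathbb R^{2d}$ we use the conventions of [CTW]. With $\sigma$ the symplectic form,
$$a*_\sigma b(X)=(2/\pi)^{d/2}\!\int a(X-Y)b(Y)e^{2i\sigma(X,Y)}dY,\qquad \mathscr F_\sigma a(X)=\pi^{-d}\!\int a(Y)e^{2i\sigma(X,Y)}dY,$$
and $a\#b=(2\pi)^{-d/2}a*_\sigma\mathscr F_\sigma b$. The norm of $\mathcal M^{p,q}$ is the $L^{p,q}$ norm of $\mathcal Va(X,Y)=\mathscr F_\sigma(ae^{-|\cdot-X|^2})(Y)$. It is a constant multiple of the $M^{p,q}$ norm. Put $\Theta(w)=\prod_i w_i^{w_i}$, with $0^0=1$.

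**Theorem 3.** *In (i) and (ii), let $1\le p_0,p_1,p_2\le2$, $b_j=1/p_j$ and $s=b_0+b_1+b_2$.*

*(i) Twisted convolution is bounded $L^{p_1}\times L^{p_2}\to L^{p_0'}$ exactly when $s\le2$. Its norm is*
$$\Big(\sqrt2\,\pi^{3/2-s}\,\frac{\Theta(\frac s2-b_0,\frac s2-b_1,\frac s2-b_2,1-\frac s2)}{\Theta(b_0,b_1,b_2)}\Big)^d .$$

*(ii) The Weyl product is bounded $L^{p_1}\times L^{p_2}\to L^{p_0'}$ exactly when $v:=(s-1)/2\le\min_j b_j$. Its norm is*
$$\Big(\pi^{1-s}\,\frac{\Theta(b_0-v,b_1-v,b_2-v,v)}{\Theta(b_0,b_1,b_2)}\Big)^d .$$

*(iii) Let $1\le q_j\le p_j\le2$ for $0\le j\le N$. The $N$-fold Weyl product $\prod_{j=1}^N\mathcal M^{p_j,q_j}\to\mathcal M^{p_0',q_0'}$ has norm*
$$\sup_{t\in(-1,1)^N}\Big(\frac{\nu_{p_0',q_0'}(t_1\cdots t_N)}{\prod_{j\ge1}\nu_{p_j,q_j}(t_j)}\Big)^d,\qquad \nu_{p,q}(t)=\Big(\frac{2\pi}{p(1-t)}\Big)^{1/p}\Big(\frac{2\pi}{q(1+t)}\Big)^{1/q}.$$
*A factor with $p=\infty$ or $q=\infty$ is read as 1.*

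Boundedness in (i) and (iii) was known; the constants are the point. The restriction on exponents in Theorem 1 is essential.

**Proposition 4.** *For every $p>2$, Theorem 1(i) fails on $L^2(\mathbb R)\times L^p(\mathbb R^2)$ for some nondegenerate Gaussian kernel.*

Particular kernels may still have Gaussian maximizers for larger exponents. I do not determine the norms of the two products in that range.

### Method

Following Lieb [L1], we rotate the tensor product of two maximizers. Lieb first shows that this product is again a maximizer, by an argument that needs linearity or positivity. We show only that the second-order condition for a maximum passes to tensor products. This is enough, because the rotation is a null direction of the second variation.

Local tensorization occurs, for output entropy, in work of Gour and Friedland [GF]. A second-order form of Lieb's rotation is used in [QX2], for positive operators and a known thermal candidate. Those authors note a similar idea in OpenAI's work on the entropy photon-number inequality. The divided differences $\alpha,\beta$ below, and their ratio, occur in [QX1]. The main new steps are the tensor inequality in Lemma 5(C) and the dimension count in Section 3, which needs no candidate maximizer.

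## 2. The second variation of an admissible norm

In Sections 2 and 3 all exponents exceed 1. An admissible space $X$ is then reflexive and smooth, and $\mathscr S$ is dense in it. Spaces of types (b) and (c) are contained in $L^2$.

The *double* of $X$ is the space of the same type and exponents in twice as many variables. In cases (a) and (c), the two copies of the first variable together form the new first variable. Thus $\|f\otimes g\|=\|f\|\|g\|$.

A *generator* is one of the operators $ix_a$ or $\partial_a$ or, on a double, $\Omega=x\cdot\partial_y-y\cdot\partial_x$. Each generates a strongly continuous group $U_t$ of isometries: modulations, translations or rotations.

Call a unit vector $f\in X$ *regular* if its norming functional $\varphi$, defined by $\langle f,\varphi\rangle=\|\varphi\|_{X^*}=1$, is a real-analytic Schwartz function. The explicit formulas for $\varphi$ below show that if $f,g$ are regular with functionals $\varphi,\psi$, then $f\otimes g$ is regular with functional $\varphi\otimes\psi$. The smooth function $\operatorname{Re}\langle U_tf,\varphi\rangle$ is maximal at $t=0$, so for every generator $L$,
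$$\operatorname{Re}\langle Lf,\varphi\rangle=0.\tag{2}$$

**Lemma 5.** *To each regular $f$ one can attach a complex space $\mathcal H_f$ with inner product $H_f$ (linear in the first slot), continuously embedded in $X$ or in $L^2$, and a bounded symmetric bilinear form $B_f$ on $\mathcal H_f$. With*
$$D_f(h)=H_f(h,h)-\operatorname{Re}B_f(h,h),$$
*they have the following properties.*

**(A)** *There is a dense subspace of $\mathcal H_f$ in which every $h$ with $\langle h,\varphi\rangle=0$ admits a curve $u_\varepsilon=f+\varepsilon h+o(\varepsilon)$ in $X$ such that*
$$\|u_\varepsilon\|=\operatorname{Re}\langle u_\varepsilon,\varphi\rangle+\tfrac12\varepsilon^2D_f(h)+o(\varepsilon^2).$$

**(B)** *For each generator $L$ we have $Lf\in\mathcal H_f$ and*
$$H_f(h,Lf)-B_f(h,Lf)=-\langle Lh,\varphi\rangle\qquad(h\in\mathcal H_f).$$

**(C)** *If $\eta\in\mathcal H_{f\otimes g}$ lies in the algebraic tensor product $\mathcal H_f\otimes\mathcal H_g$, then*
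$$D_{f\otimes g}(\eta)\ge(H_f\otimes H_g)(\eta,\eta)-\operatorname{Re}(B_f\otimes B_g)(\eta,\eta).$$

### Proof for types (a) and (b)

Let $\Gamma$ be the identity in case (a) and $V$ in case (b). Put $F=\Gamma f$, and let $M$ be the $L^p$ norm of $F$ in the first variable. The norming functional is
$$\langle h,\varphi\rangle=\int\Gamma h\,\overline F|F|^{p-2}M^{q-p}.$$
We have $F\ne0$ almost everywhere. In case (a) this holds because $\varphi$ is real-analytic, and in case (b) because $Vf$ is.

Let $\mathbb E$ be expectation for the probability density $\mu=|F|^pM^{q-p}$. Let $\Pi$ be conditional expectation given the second variable. Represent $h\in X$ by $w=\Gamma h/F=u+iv$. Then
$$\langle h,\varphi\rangle=\mathbb Ew,\qquad \|h\|^q=\mathbb E(\Pi|w|^p)^{q/p}\le(\mathbb E|w|^2)^{q/2}.$$
Define $\mathcal H_f=\{h\in X:w\in L^2(\mu)\}$ and
$$A=\tfrac p2(1-\Pi)+\tfrac q2\Pi,\qquad H_f(h,h')=\mathbb E[\overline{w'}Aw],\qquad B_f(h,h')=\mathbb E[w'(1-A)w].$$
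Then $D_f(h)=\mathbb E[u(2A-1)u+v^2]=\mathbb E\,d(w)$, where
$$d(w)=(p-1)\Pi u^2+\Pi v^2-(p-q)(\Pi u)^2\ge(q-1)\Pi|w|^2.$$
The formula $D_f=\mathbb E\,d(w)$ extends $D_f$ to $X$, with value $+\infty$ off $\mathcal H_f$.

Put $\Delta(h)=q^{-1}(\|f+h\|^q-1)-\operatorname{Re}\langle h,\varphi\rangle$. We claim that
$$\lim_{\varepsilon\to0}\frac{\Delta(\varepsilon h)}{\varepsilon^2}=\tfrac12D_f(h)\quad(h\in\mathcal H_f),\qquad
\liminf_{\varepsilon\to0}\frac{\Delta(\varepsilon h_\varepsilon)}{\varepsilon^2}\ge\tfrac12D_f(h)\quad(h_\varepsilon\to h\text{ in }X).\tag{3}$$

To see this, let
$$k(z)=p^{-1}(|1+z|^p-1)-\operatorname{Re}z,\qquad \kappa(\tau)=q^{-1}\big((1+p\tau)^{q/p}-1\big)-\tau.$$
We have $0\le k(z)\le C|z|^2$ and $\kappa\le0$. Their leading terms at zero are $\frac12((p-1)(\operatorname{Re}z)^2+(\operatorname{Im}z)^2)$ and $\frac12(q-p)\tau^2$. Moreover $\Delta(h)=\mathbb E\,\delta(w)$, where
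$$\delta(w)=\Pi k(w)+\kappa\big(\Pi u+\Pi k(w)\big),$$
and $\delta(w)\ge0$ by convexity. Since $\varepsilon^{-2}\delta(\varepsilon w)\le C\Pi|w|^2$, dominated convergence in each variable gives the first claim.

For the second, pass to a subsequence along which $w_\varepsilon\to w$ and $\Pi|w_\varepsilon-w|^p\to0$ almost everywhere. Fréchet differentiability of the $L^p$ norm gives $\Pi k(\varepsilon w_\varepsilon)=o(\varepsilon)$ almost everywhere. Fatou's lemma for $\Pi k$ then gives $\liminf\varepsilon^{-2}\delta(\varepsilon w_\varepsilon)\ge d(w)/2$. A second use of Fatou's lemma proves (3).

*Proof of (A).* Take $u_\varepsilon=f+\varepsilon h$ and use (3).

*Proof of (B).* By (2), $\|(f+U_tf)/2\|\ge1-O(t^2)$. The space $L^{p,q}$ is $q$-convex and 2-concave with constants 1, so its modulus of convexity is of power type 2 [LT, Theorem 1.f.1]. Hence $\|U_tf-f\|=O(t)$. By reflexivity the distribution $Lf$ lies in $X$. Consequently $(U_tf-f)/t=t^{-1}\int_0^tU_sLf\,ds\to Lf$ in $X$.

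For $h\in\mathcal H_f$ write $U_\varepsilon(f+\varepsilon h)=f+\varepsilon h_\varepsilon$, so that $h_\varepsilon\to h+Lf$. Since $U_\varepsilon$ is isometric and $\varphi\in\mathscr S$,
$$\Delta(\varepsilon h_\varepsilon)=\Delta(\varepsilon h)-\varepsilon^2\operatorname{Re}\big(\langle Lh,\varphi\rangle+\tfrac12\langle L^2f,\varphi\rangle\big)+o(\varepsilon^2).$$
By (3),
$$D_f(h+Lf)\le D_f(h)-2\operatorname{Re}\langle Lh,\varphi\rangle-\operatorname{Re}\langle L^2f,\varphi\rangle .$$
Taking $h=0$ shows that $Lf\in\mathcal H_f$. Replacing $(h,L)$ by $(h+Lf,-L)$ gives the reverse inequality. The terms linear in $h$ give the real part of (B). Both sides of (B) are complex-linear in $h$, so (B) follows.

*Proof of (C).* Let $A'$ belong to $g$ and $A''$ to $f\otimes g$. Thus $A''$ is built from $\Pi\otimes\Pi'$. If $\eta$ is represented by $u+iv$, the right side of (C) equals
$$\mathbb E\big[u(A\otimes1+1\otimes A'-1)u\big]+\mathbb E\big[v\big(A\otimes A'+(1-A)\otimes(1-A')\big)v\big].$$
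Because $q\le p$, we have $A\otimes1+1\otimes A'\le2A''$. Because $p\le2$, we have $0\le A,A'\le1$, so the operator acting on $v$ is at most 1. This proves (C). ∎

### Proof for type (c)

Put $r=p-1\in(0,1]$. Take the singular value decomposition $f=\sum_{i\in\mathsf S}s_ie_i\otimes e_i'$, with $0<s_i\le1$. Then $\overline\varphi=\sum s_i^re_i\otimes e_i'$. Complete $(e_i)$ and $(e_j')$ to orthonormal bases whose index sets meet only in $\mathsf S$. Put $s_i=0$ off $\mathsf S$, and identify kernels with matrices.

For $a,b\ge0$, not both zero, define
$$\alpha=\frac{a^r-b^r}{a-b},\qquad\beta=\frac{a^r+b^r}{a+b},\qquad\mathsf h=\frac{\beta+\alpha}2,\qquad\mathsf b=\frac{\beta-\alpha}2,$$
with $\alpha(a,a)=ra^{r-1}$. Let $t=(a-b)/(a+b)$ and write $|t|=\tanh z$. Then $\alpha/\beta=\tanh(rz)/\tanh z$. This ratio is at most 1. It is nondecreasing in $|t|$, because its logarithmic derivative in $z$ is $2r/\sinh 2rz-2/\sinh2z\ge0$.

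Thus $0\le\mathsf b\le\mathsf h$. Also $\mathsf b=0$ if $ab=0$, and $\mathsf h\ge\frac12$ if $a,b\le1$. Directly from the definitions,
$$b\,\mathsf h(a,b)+a\,\mathsf b(a,b)=b^r.\tag{4}$$
Set
$$H_f(h,k)=\sum\mathsf h(s_i,s_j)h_{ij}\overline{k_{ij}},\qquad B_f(h,k)=\sum_{i,j\in\mathsf S}\mathsf b(s_i,s_j)h_{ij}k_{ji}.$$
Let $\mathcal H_f\subset L^2$ consist of the matrices that vanish where $s_i=s_j=0$ and have finite $H_f$ norm.

*Proof of (B).* Each generator has the form $M\otimes1+1\otimes N$ with $M,N$ skew-symmetric. The following argument also applies to bounded skew-adjoint $M,N$. By symmetry it suffices to treat $L=M\otimes1$.

For $j\in\mathsf S$ the function $e_j$ is Schwartz, since $\varphi$ is. Put $m_{ij}=(Me_j,e_i)_{L^2}$. Then $\sum s_j^{2r}|m_{ij}|^2=\|L\overline\varphi\|_2^2<\infty$. The entries of $Lf$ are $m_{ij}s_j$, and (4) gives $\mathsf h(s_i,s_j)s_j^2\le s_j^{1+r}\le s_j^{2r}$. So $Lf\in\mathcal H_f$. Using $m_{ji}=-\overline{m_{ij}}$ and (4),
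$$H_f(h,Lf)-B_f(h,Lf)=\sum_{i}\sum_{j\in\mathsf S}h_{ij}\overline{m_{ij}}\,s_j^r=(h,L\overline\varphi)_{L^2}=-\langle Lh,\varphi\rangle .$$

*Proof of (A).* Let $h\in\mathcal H_f$ have finitely many nonzero entries. We can write $h=Z+Mf+fN$ with finitely supported matrices, where $M,N$ are skew-Hermitian and $Z$ is Hermitian and supported where $s_i=s_j>0$. Indeed:

* If $s_i\ne s_j$ are both positive, solve $h_{ij}=s_jM_{ij}+s_iN_{ij}$ and $-\overline{h_{ji}}=s_iM_{ij}+s_jN_{ij}$.
* If $s_j=0$, take $N_{ij}=h_{ij}/s_i$. If $s_i=0$, take $M_{ij}=h_{ij}/s_j$.
* On a block of equal positive singular values, put the Hermitian part of $h$ into $Z$ and the rest into $Mf$.

Let $Lu=Mu+uN$ and $u_\varepsilon=e^{\varepsilon L}(f+\varepsilon Z)$. Formula (2) holds for this $L$. So $\langle h,\varphi\rangle=0$ implies that the real number $\langle Z,\varphi\rangle$ vanishes. Since $Z$ commutes with $f$ on its support,
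$$\|u_\varepsilon\|=\big(\operatorname{Tr}(f+\varepsilon Z)^p\big)^{1/p}=1+\tfrac12\varepsilon^2D_f(Z)+o(\varepsilon^2).$$
Therefore
$$\|u_\varepsilon\|-\operatorname{Re}\langle u_\varepsilon,\varphi\rangle=\tfrac12\varepsilon^2\big(D_f(Z)-2\operatorname{Re}\langle LZ,\varphi\rangle-\operatorname{Re}\langle L^2f,\varphi\rangle\big)+o(\varepsilon^2).$$
By (B), the bracket is $D_f(Z+Lf)=D_f(h)$.

*Proof of (C).* Use primes for values at $(a',b')$, and double primes for values at $(aa',bb')\ne(0,0)$. Expanding $(aa')^r\pm(bb')^r$ gives
$$\alpha''=\frac{\alpha\beta't+\beta\alpha't'}{t+t'},\qquad\beta''=\frac{\beta\beta'+\alpha\alpha'tt'}{1+tt'}.$$
Hence
$$\alpha''-\frac{\alpha\beta'+\beta\alpha'}2=\frac{\beta\beta'}{2}\Big(\frac\alpha\beta-\frac{\alpha'}{\beta'}\Big)\frac{t^2-t'^2}{(t+t')^2}\ge0,$$
$$\beta''-\frac{\beta\beta'+\alpha\alpha'}2=\frac{(\beta\beta'-\alpha\alpha')(1-tt')}{2(1+tt')}\ge0.$$
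The first inequality extends to $t+t'=0$ by continuity. Together they say that
$$|\mathsf b''-\mathsf b\mathsf b'|\le\mathsf h''-\mathsf h\mathsf h'.$$
In the product bases, the left side of (C) minus the right side is
$$\sum(\mathsf h''-\mathsf h\mathsf h')|\eta_{IJ}|^2-\operatorname{Re}\sum(\mathsf b''-\mathsf b\mathsf b')\eta_{IJ}\eta_{JI}.$$
The coefficients are symmetric in $I,J$, so this is nonnegative. ∎

## 3. Proof of Theorem 1(ii)

Let $K=ce^{-\pi x\cdot Qx}$ with $\operatorname{Re}Q>0$. The form $\Lambda=\Lambda_K$ is then defined on all tempered distributions.

**Step 1: maximizers exist and are regular.** Expand $K$ in tensor products of Hermite functions. The coefficients decay rapidly, and the norms of the Hermite functions in $X_j^*$ grow polynomially. Thus $\Lambda$ is a norm limit of finite-rank forms, and so is weakly continuous on bounded sets. By reflexivity it attains its norm, which we normalize to 1.

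Let $f=(f_j)$ be any maximizer, normalized by $\|f_j\|=1=\Lambda(f)$. The norming functional $\varphi_j$ of $f_j$ is obtained by pairing $K$ with the other $f_i$. It is Schwartz and extends to an entire function, so $f_j$ is regular.

On $\bigoplus_j\mathcal H_{f_j}$, let $H$ and $B$ be the direct sums of the forms in Lemma 5, and put $|h|^2=H(h,h)$. Define a bounded symmetric bilinear form
$$O(h,k)=\sum_{i\ne j}\Lambda(f\text{ with }f_i\text{ replaced by }h_i\text{ and }f_j\text{ by }k_j),$$
and put $T=O+B$.

**Step 2: first-order operators.** Consider the $2n$-dimensional space of operators $L=\xi\cdot x+\zeta\cdot\partial$ with $\xi,\zeta\in\mathbb C^n$. Write $L=\sum L_j$ according to the blocks of variables, and set
$$Lf=(L_1f_1,\dots,L_mf_m),\qquad L^\sharp=-\overline\xi\cdot x+\overline\zeta\cdot\partial .$$
Let $E_f=\bigoplus_jE_{f_j}$ be the finite-dimensional space of all vectors $Lf$. The map $\sharp$ is antilinear and fixes $ix_a$ and $\partial_a$. So (B) gives
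$$H(h,L^\sharp f)-B(h,Lf)=-\sum_j\langle L_jh_j,\varphi_j\rangle.\tag{5}$$
Apply (5) to the pairs $(Lf,L^\sharp)$ and $(L^\sharp f,L)$ and subtract. Since $B$ is symmetric and the commutator is a scalar,
$$|Lf|^2-|L^\sharp f|^2=[L,L^\sharp].\tag{6}$$

Let $\mathcal L=\{\zeta\cdot(\partial-2\pi Qx):\zeta\in\mathbb C^n\}$. For $L\in\mathcal L$ we have $\langle Lu,K\rangle=0$ for every $u\in\mathscr S'$, and
$$[L,L^\sharp]=4\pi\,\overline\zeta\cdot(\operatorname{Re}Q)\zeta>0\quad\text{if }L\ne0.\tag{7}$$
In particular $\mathcal L\cap\mathcal L^\sharp=0$, so $\mathcal L$ and $\mathcal L^\sharp$ together span all the operators $L$.

The functional $\mathfrak m(L)=\sum_j\langle L_jf_j,\varphi_j\rangle$ vanishes on $\mathcal L$. By (2), $\mathfrak m(L^\sharp)=-\overline{\mathfrak m(L)}$. Hence $\mathfrak m=0$, which means that
$$\langle h_j,\varphi_j\rangle=0\qquad(h\in E_f,\ 1\le j\le m).\tag{8}$$

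For $L\in\mathcal L$, apply $\langle Lu,K\rangle=0$ to $u=f_1\otimes\dots\otimes h_j\otimes\dots\otimes f_m$ and sum over $j$. This gives $O(h,Lf)=-\sum\langle L_jh_j,\varphi_j\rangle$. By (5),
$$T(h,Lf)=H(h,L^\sharp f)\qquad(L\in\mathcal L).\tag{9}$$

**Step 3: the second-order condition.** Take $h_j$ and curves $u_j=f_j+\delta_j$ as in (A). Then $\langle\delta_j,\varphi_j\rangle=o(\varepsilon)$, and
$$\operatorname{Re}\Lambda(u)=1+\sum\operatorname{Re}\langle\delta_j,\varphi_j\rangle+\tfrac12\varepsilon^2\operatorname{Re}O(h,h)+o(\varepsilon^2),$$
$$\prod\|u_j\|=1+\sum\operatorname{Re}\langle\delta_j,\varphi_j\rangle+\tfrac12\varepsilon^2\sum D_{f_j}(h_j)+o(\varepsilon^2).$$
Maximality gives $\operatorname{Re}T(h,h)\le|h|^2$. By density and (8), this holds for all $h\in E_f$.

By Takagi's factorization of complex symmetric matrices, $E_f$ has an orthonormal basis $(v_a)$ with $T(v_a,v_b)=\tau_a\delta_{ab}$ and $\tau_a\ge0$. We have just shown that $\tau_a\le1$. Let $E_f^1$ be the span of those $v_a$ with $\tau_a=1$. For $k\in E_f^1$, the functional $T(\cdot,k)$ on $E_f$ has norm $|k|$. By (6), (7) and (9), it follows that
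$$Lf\notin E_f^1\qquad(0\ne L\in\mathcal L).\tag{10}$$

**Step 4: two maximizers.** Let $g$ be another normalized maximizer, possibly equal to $f$. Denote its functionals by $\psi_j$, and its other data by primes. Put $F_j=f_j\otimes g_j$ and $\eta_j=\Omega_jF_j$, where $\Omega_j$ is the rotation generator on the double of $X_j$. Then $\eta_j\in E_{f_j}\otimes E_{g_j}$, and
$$\eta:=\sum_j\eta_j=\sum_{a=1}^n\big(x_af\otimes\partial_ag-\partial_af\otimes x_ag\big)\in E_f\otimes E_g .$$

The function $K\otimes K$ is annihilated by $\sum_j\Omega_j$. Pair this identity with $F_1\otimes\dots\otimes\eta_i\otimes\dots\otimes F_m$ and sum over $i$. We get
$$(O\otimes O')(\eta,\eta)=-\sum_j\langle\Omega_j\eta_j,\varphi_j\otimes\psi_j\rangle .$$
By (B) on the doubles, the real part of the right side is $\sum_jD_{F_j}(\eta_j)$.

The forms $O,O'$ vanish on diagonal blocks, while $B,B'$ vanish on off-diagonal blocks. So $O\otimes B'$ and $B\otimes O'$ vanish at $(\eta,\eta)$. Now (C) yields
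$$\operatorname{Re}(T\otimes T')(\eta,\eta)=\sum_jD_{F_j}(\eta_j)+\operatorname{Re}(B\otimes B')(\eta,\eta)\ge(H\otimes H')(\eta,\eta).$$
With $\eta=\sum c_{ab}\,v_a\otimes v_b'$, this reads
$$\operatorname{Re}\sum\tau_a\tau_b'c_{ab}^2\ge\sum|c_{ab}|^2.$$
Hence $c_{ab}=0$ unless $\tau_a=\tau_b'=1$. In other words,
$$\eta\in E_f^1\otimes E_g^1.\tag{11}$$

**Step 5: a dimension count.** For a linear functional $\lambda$ on $E_g$, define
$$L_\lambda=\sum_a\big(\lambda(\partial_ag)\,x_a-\lambda(x_ag)\,\partial_a\big).$$
The map $\lambda\mapsto L_\lambda$ is injective. By (11), $L_\lambda f=(1\otimes\lambda)\eta\in E_f^1$. By (10), the range of this map meets the $n$-dimensional space $\mathcal L$ only in zero. Therefore $\dim E_g\le n$.

The $n$ vectors $x_ag$ are linearly independent, because each $g_j$ is a nonzero locally integrable function. So they span $E_g$. It follows that
$$\nabla g_j=-2\pi(A_jx)\,g_j$$
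in distributions, for some complex matrices $A_j$. Equality of mixed derivatives makes $A_j$ symmetric. Hence $g_j=c_je^{-\pi x\cdot A_jx}$, and $g_j\in X_j$ forces $\operatorname{Re}A_j>0$. Thus every maximizer consists of Gaussians.

In particular $\dim E_f=n$. By (10), $E_f=\mathcal Lf$ and $E_f^1=0$. So $\eta=0$ by (11). If $f_j$ has matrix $\widetilde A_j$, then
$$\eta_j=2\pi\,x\cdot(\widetilde A_j-A_j)y\;f_j(x)g_j(y).$$
Therefore $\widetilde A_j=A_j$, which proves uniqueness. ∎

## 4. Proof of Theorem 1(i)

Let $\mathcal R_\varepsilon=e^{-\varepsilon|x|^2}e^{\varepsilon\nabla^2}e^{-\varepsilon|x|^2}$. Each factor is an average of modulations or of translations, so $\mathcal R_\varepsilon$ is a contraction on every admissible space. It preserves Gaussians and maps bounded subsets of $\mathscr S'$ to bounded subsets of $\mathscr S$. Also $\mathcal R_\varepsilon f\to f$ in $\mathscr S$ for $f\in\mathscr S$.

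The kernel $K_\varepsilon=\mathcal R_\varepsilon K$ is nondegenerate. Indeed, $e^{\varepsilon\nabla^2}(e^{-\varepsilon|x|^2}K)$ is an absolutely convergent Gaussian integral. It is therefore a bounded function $c'e^{-\pi x\cdot Q'x}$ with $c'\neq0$, so $\operatorname{Re}Q'\ge0$. Note that $\Lambda_{K_\varepsilon}(f)=\Lambda_K(\mathcal R_\varepsilon f)$.

Let $C_G$ be the Gaussian supremum, which we may assume finite. For $0<\delta<1$, define $X_j^\delta$ by replacing each exponent $p$ of $X_j$ with $\max(p,1+\delta)$. Let $g^\delta$ be a normalized Gaussian maximizer of $\Lambda_{K_\varepsilon}$ on $\prod X_j^\delta$, given by (ii). For Schwartz functions $f_j$,
$$|\Lambda_K(\mathcal R_\varepsilon f)|\le|\Lambda_K(\mathcal R_\varepsilon g^\delta)|\prod_j\|f_j\|_{X_j^\delta}\le C_G\prod_j\|\mathcal R_\varepsilon g_j^\delta\|_{X_j}\|f_j\|_{X_j^\delta}.$$

The norms of $X_j^\delta$ are dominated by a single Schwartz seminorm. As $\delta\to0$ they converge pointwise on $\mathscr S$ to the norm of $X_j$. They therefore converge uniformly on bounded subsets of $\mathscr S$, since these are precompact. By Hölder's inequality the $g_j^\delta$ are bounded in $\mathscr S'$. Hence, for fixed $\varepsilon$,
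$$\|\mathcal R_\varepsilon g_j^\delta\|_{X_j}=\|\mathcal R_\varepsilon g_j^\delta\|_{X_j^\delta}+o(1)\le1+o(1).$$
Let $\delta\to0$ and then $\varepsilon\to0$. ∎

Call a *symmetry* any map $(f_j)\mapsto(f_j\circ O_j)$ or $(f_j)\mapsto(\overline{f_j}\circ O_j)$, with $O_j$ orthogonal, that preserves $|\Lambda_K|$ and all the norms $X_j^\delta$.

**Corollary 6.** *In Theorem 1(i) it suffices to use tuples of Gaussians $e^{-\pi x\cdot A_jx}$ that are fixed by every symmetry.*

*Proof.* Symmetries commute with $\mathcal R_\varepsilon$. By uniqueness they fix $g^\delta$, and hence $\mathcal R_\varepsilon g^\delta$, up to scalars. These are the only Gaussians used above. ∎

## 5. Proof of Theorem 2

By Theorem 1 we need only consider Gaussians. The argument is a symplectic version of the Gaussian finiteness argument in [BCCT].

Let $g$ be an $L^2$-normalized Gaussian on $\mathbb R^n$ with matrix $A_1+iA_2$. Its Wigner function is
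$$W_g(x,\xi)=\int g(x+\tfrac y2)\overline{g(x-\tfrac y2)}e^{-2\pi iy\cdot\xi}dy=2^ne^{-2\pi G(x,\xi)},$$
where
$$G(x,\xi)=x\cdot A_1x+(\xi+A_2x)\cdot A_1^{-1}(\xi+A_2x).$$
As $g$ varies, $G$ runs over all positive definite symplectic matrices [F, Chapter 4].

Absorb $e^{-\pi x\cdot Rx}$ into an extra factor by putting $\ell_0=R^{1/2}$ and taking $g_0$ to be the fixed Gaussian with $G_0=1$. Write $\ell=(\ell_0,\dots,\ell_m)$ and $G=\bigoplus_{j\ge0}G_j$. Since $\ell$ is injective,
$$U=\{(\ell x,\xi):Sx+\ell^T\xi=0\}$$
is a Lagrangian subspace. Expand $|\Lambda(g)|^2$ in the variables $x\pm y/2$ and use Fourier inversion. With constants independent of $g$, this gives
$$|\Lambda(g)|^2=c\int_UW_{g_0\otimes\dots\otimes g_m}=c'\det(G|_U)^{-1/2}.$$
Also $\|g_j\|_{p_j}=c_j\det(G_j|_{N_j})^{\theta_j/4}$, where $\theta_j=2/p_j-1\ge0$. So the inequality holds exactly when
$$\Psi(G)=\log\det(G|_U)+\sum_{j\ge1}\theta_j\log\det(G_j|_{N_j})$$
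is bounded below.

For an isotropic subspace $I$ put $\chi(U,I)=\dim I-2\dim(U\cap I)$. If $I=0\oplus I_1\oplus\dots\oplus I_m$, then $U\cap I\cong\mathcal Z\cap\bigoplus I_j$. Thus (1) says that
$$\chi(U,I)+\sum_j\theta_j\chi(N_j,I_j)\ge0.\tag{12}$$

Let $J$ be the standard symplectic matrix. A positive definite symplectic matrix on $\mathbb R^{2n}$ has an orthonormal eigenbasis $e_1,\dots,e_n,Je_n,\dots,Je_1$. The eigenvalues are $e^{-\tau_1},\dots,e^{-\tau_n},e^{\tau_n},\dots,e^{\tau_1}$, with $\tau_1\ge\dots\ge\tau_n\ge0$.

Consider a sequence $G^\nu$ of such matrices whose eigenbases converge. Let $I^\nu(t)$ be the span of the *limit* vectors $e_i$ with $\tau_i^\nu>t$. We claim that, for any Lagrangian $U$,
$$\log\det(G^\nu|_U)\ge\int_0^\infty\chi(U,I^\nu(t))\,dt-O(1),\tag{13}$$
with equality up to $O(1)$ if the eigenbases are constant.

To prove this, let $\lambda_1^\nu\le\dots\le\lambda_{2n}^\nu$ be the eigenvalues. Let $\mathcal F_i$ be the span of the first $i$ limit basis vectors. Let $\Sigma$ be the set of $n$ indices at which $\dim(U\cap\mathcal F_i)$ jumps. Choose a basis $u_i\in\mathcal F_i\setminus\mathcal F_{i-1}$, $i\in\Sigma$, of $U$.

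In the limit basis, the coordinate minor of these vectors indexed by $\Sigma$ is triangular and nonzero. The Cauchy–Binet formula therefore gives $\det(G^\nu|_U)\ge c\prod_{i\in\Sigma}\lambda_i^\nu$ for large $\nu$. For constant bases, Hadamard's inequality gives the matching upper bound.

Write $I=I^\nu(t)$, and let $I^\sigma$ be its symplectic complement. The number of $i\in\Sigma$ with $\log\lambda_i^\nu<-t$ is $\dim(U\cap I)$. The number with $\log\lambda_i^\nu>t$ is
$$n-\dim(U\cap I^\sigma)=\dim I-\dim(U\cap I),$$
because $U\cap I^\sigma=(U+I)^\sigma$. Integrating the difference over $t$ proves (13).

Suppose that (12) holds but $\Psi(G^\nu)\to-\infty$. Choose every eigenvector inside a block. Pass to a subsequence along which the assignment to blocks is constant and the bases converge. Apply (13) to $U$ and to each $N_j$. Since $\theta_j\ge0$ and $G_0=1$, condition (12) gives $\Psi(G^\nu)\ge-O(1)$, a contradiction.

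Conversely, suppose that (12) fails for $I$. Let $G$ be $e^{-\tau}$ on $I$, $e^\tau$ on $JI$, and 1 on their orthogonal complement. The equality case of (13) shows that $\Psi(G)\to-\infty$ as $\tau\to\infty$. ∎

## 6. Proof of Theorem 3

Gaussian kernels are stable under tensor products, linear changes of variables, multiplication by bounded functions $e^{-\pi x\cdot Qx}$, and partial Fourier transforms [H, §5]. Thus the forms
$$\langle a_0,a_1*_\sigma a_2\rangle,\qquad\langle a_0,a_1\#a_2\rangle,\qquad\langle F_0,\mathcal V(a_1\#\cdots\#a_N)\rangle$$
have Gaussian kernels. In the last one we take $F_0\in L^{p_0,q_0}$.

The group $U(d)=O(2d)\cap Sp(2d,\mathbb R)$ acts by symmetries on all three forms. So does complex conjugation combined with $(x,\xi)\mapsto(x,-\xi)$. On $F_0$ these maps act in both variables. The group $U(d)$ is transitive on the sphere. By Corollary 6 it therefore suffices to take each $a_j$ of the form $\gamma_\lambda=e^{-\lambda|X|^2}$ with $\lambda>0$.

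Completing the square gives
$$\gamma_\lambda*_\sigma\gamma_\mu=\frac{(2\pi)^{d/2}}{(\lambda+\mu)^d}\,\gamma_{\frac{1+\lambda\mu}{\lambda+\mu}},\qquad
\gamma_\lambda\#\gamma_\mu=\frac{1}{(1+\lambda\mu)^d}\,\gamma_{\frac{\lambda+\mu}{1+\lambda\mu}},\qquad
\|\gamma_\lambda\|_p=\Big(\frac\pi{p\lambda}\Big)^{d/p}.$$
The $d$-th roots of the norms in (i) and (ii) are therefore the suprema over $\lambda_j>0$ of
$$\frac{\sqrt2\,\pi^{3/2-s}}{\Theta(b)}\cdot\frac{\lambda_0^{b_0}\lambda_1^{b_1}\lambda_2^{b_2}}{\lambda_1\lambda_2+\lambda_0\lambda_2+\lambda_0\lambda_1+1}
\qquad\text{and}\qquad
\frac{\pi^{1-s}}{\Theta(b)}\cdot\frac{\lambda_0^{b_0}\lambda_1^{b_1}\lambda_2^{b_2}}{\lambda_0+\lambda_1+\lambda_2+\lambda_0\lambda_1\lambda_2}.$$

In each case let $y_0,\dots,y_3$ be the monomials in the denominator. Their ratios take arbitrary positive values. The numerator is $\prod y_i^{w_i}$, where $w$ is the quadruple in the statement of the theorem and $\sum w_i=1$. By the weighted arithmetic–geometric mean inequality, the supremum of $\prod y_i^{w_i}/\sum y_i$ is $\Theta(w)$ if all $w_i\ge0$. Otherwise it is infinite. The inequalities $s/2\ge b_j$ hold automatically. This proves (i) and (ii).

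For (iii), put $t=(1-\lambda)/(1+\lambda)$ and $\rho_t=(1+\lambda)^d\gamma_\lambda$. Then $\rho_t\#\rho_{t'}=\rho_{tt'}$ and
$$|\mathcal V\rho_t(X,Y)|=e^{-(1-t)|X|^2/2-(1+t)|Y|^2/2}.$$
Hence $\|\rho_t\|_{\mathcal M^{p,q}}=\nu_{p,q}(t)^d$, which gives the formula. ∎

## 7. Proof of Proposition 4

Put $q=p'<2$, $s=q/2$ and $\rho=s^{-1/4}>1$. The Bargmann transform
$$F(z)=\pi^{-1/4}\int e^{-x^2/2+\sqrt2xz-z^2/2}f(x)\,dx$$
is unitary from $L^2(\mathbb R)$ onto the entire functions in $L^2(\mathbb C,\pi^{-1}e^{-|z|^2})$. Define
$$\mathcal Tf(z)=F(\rho z)\big(\pi^{-1}e^{-|z|^2}\big)^{1/q}.$$
Its kernel is a nondegenerate Gaussian, because $\rho^2/2<1/q$.

A Gaussian $f$ corresponds to a multiple of $F=e^{cz^2/2}$ with $|c|<1$. For this $F$, Bernoulli's inequality gives
$$\|\mathcal Tf\|_q=(1-s|c|^2)^{-1/(4s)}\le(1-|c|^2)^{-1/4}=\|f\|_2 .$$
So the Gaussian supremum for the form $\langle\mathcal Tf,h\rangle$ on $L^2\times L^p$ is at most 1.

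For $F=1+\varepsilon z^3$, however,
$$\|f\|_2=1+3\varepsilon^2+o(\varepsilon^2),\qquad\|\mathcal Tf\|_q=1+3s\rho^6\varepsilon^2+o(\varepsilon^2).$$
Since $s\rho^6=\rho^2>1$, the norm of the form exceeds 1. ∎

## References

[Be] W. Beckner, Inequalities in Fourier analysis, *Ann. of Math.* 102 (1975).

[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, The Brascamp–Lieb inequalities: finiteness, structure and extremals, *Geom. Funct. Anal.* 17 (2008).

[BL] H. J. Brascamp, E. H. Lieb, Best constants in Young's inequality, its converse, and its generalization to more than three functions, *Adv. Math.* 20 (1976).

[CLTT] M. Christ, X. Li, T. Tao, C. Thiele, On multilinear oscillatory integrals, nonsingular and singular, *Duke Math. J.* 130 (2005).

[CTW] E. Cordero, J. Toft, P. Wahlberg, Sharp results for the Weyl product on modulation spaces, arXiv:1311.1405.

[F] G. B. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

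[GA] Y. Gao, G. Adesso, Gaussian is all you need: Rényi optimizers and optical channel simulation, arXiv:2611.33955.

[GF] G. Gour, S. Friedland, The minimum entropy output of a quantum channel is locally additive, *IEEE Trans. Inform. Theory* 59 (2013).

[H] L. Hörmander, Symplectic classification of quadratic forms, and general Mehler formulas, *Math. Z.* 219 (1995).

[KR] A. Klein, B. Russo, Sharp inequalities for Weyl operators and Heisenberg groups, *Math. Ann.* 235 (1978).

[L1] E. H. Lieb, Gaussian kernels have only Gaussian maximizers, *Invent. Math.* 102 (1990).

[L2] E. H. Lieb, Integral bounds for radar ambiguity functions and Wigner distributions, *J. Math. Phys.* 31 (1990).

[LT] J. Lindenstrauss, L. Tzafriri, *Classical Banach Spaces II*, Springer, 1979.

[O] K. O'Neill, A sharpened inequality for twisted convolution, arXiv:1810.02050.

[QX1] H. Qiu, X. Xiong, Noncommutative sharp Hausdorff–Young inequalities, arXiv:2609.10424.

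[QX2] H. Qiu, X. Xiong, Quantum sharp Young inequality, arXiv:2612.16469.
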